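\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\operatorname{Prob}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}
\title{Exactness of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that free Burnside groups of sufficiently large odd exponent
are exact, and hence uniformly embeddable in a Hilbert space. They are
in fact bi-exact, so their von Neumann algebras are solid. The same
holds for the Burnside quotients of a torsion-free hyperbolic group.
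\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group is exact if it has Yu's Property $A$, or
equivalently if its reduced $C^*$-algebra is exact \cite{GK,HR,Oz1}.
Such a group embeds uniformly in a Hilbert space and satisfies the
Coarse Baum--Connes Conjecture \cite{Yu}. Ozawa showed that a stronger
condition, now called bi-exactness, forces the group von Neumann
algebra to be solid \cite{Oz2,BO}. Hyperbolic groups have both
properties.

These properties do not pass to direct limits of quotients. Gromov's
groups containing expanders are limits of hyperbolic groups, and they
are not uniformly embeddable \cite{Gr}. The classical limits of this
kind are the free Burnside groups $B(m,n)=F_m/F_m^n$, where $G^n$
denotes the subgroup of $G$ generated by all $n$-th powers. For
$m\geq2$ and large odd $n$ they are infinite, by the theorem of Novikov
and Adian \cite{Ad1}, and non-amenable \cite{Ad2}. To our knowledge it
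was not known whether any infinite free Burnside group is exact, or
even uniformly embeddable. The identity $x^n=1$ cannot decide the
question by itself: Coulon and Gruber have constructed finitely
generated groups of large odd exponent that contain expanders
\cite{CG}.

We approach the question by gluing. A group is exact if, with high
probability, it can be lifted to an exact group in a way that respects
its Cayley graph. The following is a summary of
Theorem~\ref{gluing}.

\begin{mainthm}
Let $\Gamma$ be a finitely generated group. Suppose that for every
$\eps>0$ there are an exact group $G$ mapping onto $\Gamma$ and a
random section $\Gamma\to G$ which, at each point, commutes with
multiplication by given generators with probability at least $1-\eps$.
Then $\Gamma$ is exact. If the groups $G$ are bi-exact, so is $\Gamma$.
\end{mainthm}

This resembles a theorem of Dadarlat and Guentner \cite{DG}. They glue a space
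from pieces by means of a slowly varying partition of unity, and ask of
the pieces that they be exact, not that they be bounded. Here the
pieces are the parts of $\Gamma$ on which a section respects the edges,
and the law of the section takes the place of the partition of unity.

The substance of the paper is the construction of the sections. We use
the description of Burnside groups due to Delzant and Gromov
\cite{DeG}, in the form given by Coulon \cite{Co}. It presents the
group as the limit of a sequence of small cancellation quotients
$G_k\to G_{k+1}$. We invert each of these maps by a random section.
Lifting a path requires a choice of side whenever the path runs about
halfway around a relator, and we make these choices with a random
threshold. The probability of an error decays geometrically with $k$,
so infinitely many sections can be composed. This gives our main
result.

\begin{mainthm}
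Let $G$ be a non-cyclic torsion-free hyperbolic group. For all
sufficiently large odd $n$ the group $G/G^n$ is exact, and indeed
bi-exact. In particular this holds for the free Burnside groups
$B(m,n)$ of large odd exponent.
\end{mainthm}

It follows that $B(m,n)$ is uniformly embeddable and that its von
Neumann algebra is a solid, prime factor (Corollary~\ref{burnside}).

The closest earlier results that we know are the following. Ozawa
proved that a group hyperbolic relative to exact subgroups is exact
\cite{Oz3}; \cite{DG} contains another proof and the analogue for
uniform embeddability, and Oyakawa proved the analogue for
bi-exactness \cite{Oy}. Sledd showed that finitely generated
$C'(1/6)$ groups, even infinitely presented ones, have Assouad--Nagata
dimension at most two, and so are exact \cite{Sl}. None of these
theorems applies to an infinite Burnside group, whose relators contain
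long pieces of shorter relators at every scale.

Two ingredients of our construction have well-known antecedents. The
problem of choosing sides consistently is familiar from the
Novikov--Adian theory and from the canonical representatives of Rips
and Sela \cite{RS}. We also need distant choices to be exponentially
insensitive to the endpoints of a path, as in Mineyev's bicombing
\cite{Mi}. Our spaces do not have uniformly bounded geometry, so we
obtain this from a visual metric instead of from averaging.

\section{Preliminaries}

Throughout, $S$ is a finite symmetric generating set containing $1$,
and $|x|$ is word length. We write $\Prob(\Gamma)$ for the probability
measures on $\Gamma$, with the $\ell^1$-norm and the left translation
action. We take as our definition of exactness the characterization
by partitions of unity in \cite[Section~2]{DG}. For a word metric it
is enough to test it on neighboring points.

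\begin{definition}
A finitely generated group $\Gamma$ is \emph{exact} if for every
$\eps>0$ there is a partition of unity $(\varphi_i)_{i\in I}$ on
$\Gamma$, with supports of uniformly bounded diameter, such that
\[
 \sum_{i\in I}|\varphi_i(xt)-\varphi_i(x)|\leq\eps
 \qquad\text{for all $x\in\Gamma$, $t\in S$.}
\]
It is \emph{bi-exact} if it is exact and there is a map
$\mu:\Gamma\to\Prob(\Gamma)$ such that
\[
 \lim_{x\to\infty}\|\mu(sxt)-s\mu(x)\|_1=0
 \qquad\text{for all $s,t\in\Gamma$.}
\]
\end{definition}

Hyperbolic groups are bi-exact, and so are subgroups of bi-exact groups
\cite[Section~5.3 and Chapter~15]{BO}. The next observation is
standard.

\begin{lemma}\label{approximate}
Let $\Gamma$ be exact. Suppose that for every $\eps>0$ there are
$\mu:\Gamma\to\Prob(\Gamma)$ and $R>0$ such that
$\|\mu(sxt)-s\mu(x)\|_1\leq\eps$ whenever $s,t\in S$ and $|x|\geq R$.
Then $\Gamma$ is bi-exact.
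\end{lemma}

\begin{proof}
Choose $\mu_j$ and $R_j$ for $\eps=1/j$, with $R_{j+1}\geq R_j+3$. For
$|x|\geq R_1$ let $m(x)$ be the largest $j$ with $R_j\leq|x|$, and let
$\mu(x)$ be the average of $\mu_1(x),\dots,\mu_{m(x)}(x)$. Define $\mu$
arbitrarily at the remaining points. If $s,t\in S$ and $m=m(x)\geq2$,
then $|m(sxt)-m|\leq1$, and so
\[
 \|\mu(sxt)-s\mu(x)\|_1\leq\frac2m+\frac1m\sum_{j=1}^m\frac1j .
\]
This tends to $0$ as $x\to\infty$. For general $s$ and $t$, write them
as words in $S$.
\end{proof}

In a metric space, $B(x,R)$ denotes the open ball, and
\[
 (x|y)_w=\tfrac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr).
\]
The space is \emph{$\delta$-hyperbolic} if
$(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$ for all $w,x,y,z$. We work
in length spaces, where geodesics need not exist. Call a path
\emph{short} if its length exceeds the distance between its endpoints
by at most $\delta$. Subpaths of short paths are short.

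\begin{lemma}\label{thin}
Let $Z$ be a $\delta$-hyperbolic length space.
\begin{enumerate}
\item If $\gamma$ is a short path from $x$ to $y$, then
$d(w,\gamma)\leq(x|y)_w+3\delta$ for every $w$.
\item Let $p,p'$ lie on short paths from $w$ to $z,z'$. If
$d(w,p)=d(w,p')\leq(z|z')_w$, then $d(p,p')\leq5\delta$.
\item Let $\gamma,\gamma':[0,1]\to Z$ be short paths of constant speed
whose initial points, and whose terminal points, are at most $\delta$
apart. Then $d(\gamma(t),\gamma'(t))\leq7\delta$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose $p$ on $\gamma$ with $(x|p)_w=(p|y)_w$, and call this
number $m$. Then $m\leq(x|y)_w+\delta$, while shortness gives
$2m\geq d(w,p)+(x|y)_w-\delta/2$.

For (ii), put $s=d(w,p)$. Both $(p|z)_w$ and $(p'|z')_w$ are at least
$s-\delta/2$. Hence $(p|p')_w\geq s-5\delta/2$.

For (iii), let $\gamma$ run from $x$ to $y$ and have length $\ell$. The
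length of $\gamma'$ is at most $\ell+3\delta$. With $p=\gamma(t)$ and
$p'=\gamma'(t)$, hyperbolicity gives
\begin{align*}
 d(p,p')+d(x,y)&\leq
 \max\{d(x,p)+d(p',y),\,d(x,p')+d(p,y)\}+2\delta\\
 &\leq\ell+6\delta .
\end{align*}
Finally, $d(x,y)\geq\ell-\delta$.
\end{proof}

We shall use a visual metric on the space itself (compare \cite{BHK}).
Assume that $\delta\geq1$, and put $\kappa=\log2/\log(2e^\delta)$.

\begin{lemma}\label{visual}
Let $Z$ be $\delta$-hyperbolic, and for $w,x,y\in Z$ put
\[
 D_w(x,y)=\bigl(e^{-(x|y)_w}\min\{1,d(x,y)\}\bigr)^\kappa .
\]
There are metrics $\varrho_w$ on $Z$ with
$D_w/4\leq\varrho_w\leq D_w$ and such that
$\varrho_{gw}(gx,gy)=\varrho_w(x,y)$ for every isometry $g$.
\end{lemma}

\begin{proof}
We claim that $D_w(x,z)\leq2\max\{D_w(x,y),D_w(y,z)\}$. By symmetry
assume that $d(x,y)\leq d(y,z)$. If $d(x,y)\geq1$, the claim follows
from hyperbolicity. Otherwise $(x|z)_w\geq(y|z)_w-1$ and
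$d(x,z)\leq2d(y,z)$, so that $D_w(x,z)\leq(2e)^\kappa D_w(y,z)$. This
proves the claim. Let $\varrho_w(x,y)$ be the infimum of
$\sum_iD_w(x_i,x_{i+1})$ over finite chains from $x$ to $y$. By Frink's
lemma \cite{Fr}, the claim implies $\varrho_w\geq D_w/4$.
\end{proof}

\section{Gluing groups using random sections}

In this section all groups are quotients of a fixed group $G_0$
generated by $S$. Thus an element of any of them can be multiplied on
either side by an element of $S$.

\begin{definition}
Let $\pi:G\to\Gamma$ be an epimorphism compatible with the maps from
$G_0$. An \emph{$\eps$-section} of $\pi$ is a random map
$\sigma:\Gamma\to G$ such that $\pi\circ\sigma=\mathrm{id}$ and
\[
 \mathbf P\bigl(\sigma(sxt)\neq s\sigma(x)t\bigr)\leq\eps
 \qquad\text{for all $x\in\Gamma$ and $s,t\in S$.}
\]
Here ``random'' means that the $\sigma(x)$ are random variables on a
common probability space.
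\end{definition}

\begin{theorem}\label{gluing}
Suppose that for every $\eps>0$ there is an epimorphism
$\pi:G\to\Gamma$ which has an $\eps$-section and for which $G$ is exact
\textup{(}respectively, bi-exact\textup{)}. Then $\Gamma$ is exact
\textup{(}respectively, bi-exact\textup{)}.
\end{theorem}

\begin{proof}
Fix $\eps$, and let $G$, $\pi$ and $\sigma$ be as in the statement. Let
$(\psi_i)$ be a partition of unity on $G$ as in the definition of
exactness, for the same $\eps$. Put
\[
 \varphi_i(x)=\mathbf E\,\psi_i(\sigma(x)),\qquad x\in\Gamma .
\]
This is a partition of unity on $\Gamma$. The support of $\varphi_i$
lies in the image under $\pi$ of the support of $\psi_i$. Since $\pi$
does not increase distances, these supports are uniformly bounded. For
$t\in S$ we distinguish whether or not $\sigma(xt)=\sigma(x)t$, and
obtain
\[
 \sum_i|\varphi_i(xt)-\varphi_i(x)|\leq
 \mathbf E\sum_i|\psi_i(\sigma(xt))-\psi_i(\sigma(x))|\leq\eps+2\eps .
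\]
Hence $\Gamma$ is exact.

Now suppose that $G$ is bi-exact. Choose $\nu:G\to\Prob(G)$ and $R$
such that $\|\nu(sgt)-s\nu(g)\|_1\leq\eps$ for $s,t\in S$ and
$|g|\geq R$. Put $\mu(x)=\mathbf E\,\pi_*\nu(\sigma(x))$. Every lift of
$x$ has length at least $|x|$. Therefore
$\|\mu(sxt)-s\mu(x)\|_1\leq3\eps$ for $s,t\in S$ and $|x|\geq R$, and
Lemma~\ref{approximate} applies.
\end{proof}

\section{Random sections coming from the geometry of small cancellation}

We first isolate the features of a small cancellation quotient that we
need. Fix constants
\[
 \delta\geq1,\qquad\rho\geq10^5\delta,\qquad r=\rho/10,\qquad
 \eta=1/100 .
\]

\begin{definition}\label{rotation}
Let a group $G$ act by isometries on a length space $E$. Let $V\subset
E$ be a $G$-invariant set of points, called \emph{apexes}, any two of
which are at least $2\rho$ apart. Let $o\in E$ be a point with trivial
stabilizer and with $d(o,V)\geq\rho$. Let $K$ be a normal subgroup of
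$G$, and let $q:E\to Z=E/K$ be the quotient map. We call
$G\to\bar G=G/K$ a \emph{rotation quotient} if the following hold.
\begin{enumerate}
\item[(Q1)] With the quotient metric, $Z$ is a $\delta$-hyperbolic
length space.
\item[(Q2)] If $d(x,V)>r/2$, then $q$ maps $B(x,r/10)$ isometrically
onto $B(q(x),r/10)$.
\item[(Q3)] For each $v\in V$ there is a function
$\theta_v:B(v,\rho)\setminus\{v\}\to\R$ such that:
\begin{enumerate}
\item[(a)] $\theta_{gv}\circ g-\theta_v$ is constant for every
$g\in G$;
\item[(b)] the stabilizer of $v$ in $K$ is generated by an element $h$
with $\theta_v\circ h=\theta_v+1$;
\item[(c)] $\theta_v$ varies by at most $\eta$ along any path of length
at most $\rho$ in the shell $\{x:r/2<d(x,v)<\rho\}$.
\end{enumerate}
\end{enumerate}
\end{definition}

One should think of $\theta_v$ as the angle around $v$, measured in
full turns of the quotient. The object of this section is to prove the
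following.

\begin{proposition}\label{section}
There is a constant $C$, depending only on $\delta$ and $\rho$, with
the following property. Every rotation quotient $G\to\bar G$ has
sections $\sigma_c:\bar G\to G$, indexed by $c\in(0,1)$, such that:
\begin{enumerate}
\item for each $x\in\bar G$, the map $c\mapsto\sigma_c(x)$ is a step
function;
\item if $g\in G$ and $d(o,go)\leq1$, then $\sigma_c(\bar g)=g$ for all
$c$;
\item if $a,b\in G$ both move $o$ by at most $s\leq1$, then for each
$x\in\bar G$ the set
$\{c:\sigma_c(\bar ax\bar b)\neq a\sigma_c(x)b\}$ has Lebesgue measure
at most $Cs^\kappa$.
\end{enumerate}
\end{proposition}

Fix a rotation quotient. Put $\bar o=q(o)$ and $O=\bar G\bar o$. The
points of $q(V)$ will also be called apexes. They are at least $2\rho$
apart, and at least $\rho$ from $O$. The action of $\bar G$ on $O$ is
free: if $\bar g\bar o=\bar o$, then $go=ko$ for some $k\in K$, so
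$g=k$.

By (Q2), $q$ is a locally isometric covering map over the set of points
at distance more than $r/2$ from the apexes. A path in this set has a
unique lift with a given initial point, and the lift has the same
length.

Let $w\in Z$ be an apex. The preimage of $B(w,\rho)$ is the disjoint
union of the balls $B(v,\rho)$ with $q(v)=w$. On such a ball
$d(x,v)=d(q(x),w)$. By (Q3)(b), the lifts to $B(v,\rho)$ of a point
$p\in B(w,\rho)\setminus\{w\}$ are mapped bijectively by $\theta_v$
onto a coset of $\Z$ in $\R$. For $p,p'\in B(w,\rho)\setminus\{w\}$
with lifts $x,x'$ in the same ball $B(v,\rho)$, define
\[
 \alpha_w(p,p')=\theta_v(x')-\theta_v(x)\in\R/\Z .
\]
By (Q3)(a) and (b), this does not depend on the choices and is
$\bar G$-invariant. It satisfies
$\alpha_w(p,p'')=\alpha_w(p,p')+\alpha_w(p',p'')$. For $t\in\R/\Z$ we
write $|t|$ for the distance from $t$ to $0$.

For each apex $w$ and each $z\in O$, choose a point $p_w(z)$ at
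distance $r$ from $w$ on a short path from $w$ to $z$. Since $\bar G$
acts freely on the pairs $(w,z)$, we can do this equivariantly. Define
the \emph{angle} between $y,z\in O$ at $w$ by
\[
 t_w(y,z)=\alpha_w(p_w(y),p_w(z))\in\R/\Z .
\]

\begin{lemma}\label{direction}
Let $w$ be an apex and let $z\in O$.
\begin{enumerate}
\item If $z'\in O$ and $(z|z')_w\geq r$, then $|t_w(z,z')|\leq\eta$.
\item If $d(w,u)\leq4r$ and $(z|u)_w\geq r$, then
$|\alpha_w(p_w(z),u)|\leq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), Lemma~\ref{thin}(ii) shows that $p_w(z)$ and $p_w(z')$ are
joined by a path of length at most $6\delta$. In (ii), we have
$d(w,u)\geq r$. Take a short path from $w$ to $u$, and let $p$ be its
last point at distance $r$ from $w$. Join $p_w(z)$ to $p$ by a path of
length at most $6\delta$, and continue to $u$. In both cases we have a
path of length at most $\rho$ in the shell around $w$. Lift it and
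apply (Q3)(c).
\end{proof}

We next choose real representatives for the angles. Small angles
should have small representatives. A jump near the angle $1/2$ is then
unavoidable, and we let its position depend on the parameter $c$.

Let $\varrho_w$ be the metric of Lemma~\ref{visual}, put
$M=4e^{\kappa r}$, and define
\begin{gather*}
 A_w=\{(y,z)\in O\times O:t_w(y,z)\in[\tfrac15,\tfrac25]+\Z\},\\
 f_w(y,z)=\min\Bigl\{1,\;M\inf_{(y',z')\in A_w}
 \bigl(\varrho_w(y,y')+\varrho_w(z,z')\bigr)\Bigr\}.
\end{gather*}
If $A_w$ is empty, then $f_w=1$. Let $t\in[0,1)$ represent $t_w(y,z)$,
and put
\[
 \omega_w^c(y,z)=
 \begin{cases}
 t&\text{if $t<\frac15$, or if $\frac15\leq t\leq\frac45$ and
   $f_w(y,z)<c$,}\\
 t-1&\text{otherwise.}
 \end{cases}
\]
Both $f_w(y,z)$ and $\omega_w^c(y,z)$ are unchanged when an element of
$\bar G$ is applied to $w$, $y$ and $z$.

\begin{lemma}\label{winding}
Let $w$ be an apex and let $y,z,y',z'\in O$.
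\begin{enumerate}
\item If $t_w(y,z)$ has a representative in $[-\frac25,\frac25]$, then
$\omega_w^c(y,z)$ is that representative, for all $c$.
\item If $d(y,y')\leq s$ and $d(z,z')\leq s$, where $s\leq1$, then
\[
 |\omega_w^c(y,z)-\omega_w^c(y',z')|\leq2\eta
\]
for all $c$ outside an interval of length at most
\[
 Ms^\kappa\bigl(e^{-\kappa(d(w,y)-1)}+e^{-\kappa(d(w,z)-1)}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), it suffices to show that $f_w(y,z)=0$ when
$t\in[\frac15,\frac25]$ and that $f_w(y,z)=1$ when
$t\in[\frac35,\frac45]$. The first assertion is clear. For the second,
let $(y_1,z_1)\in A_w$. The angles $t_w(y,z)$ and $t_w(y_1,z_1)$ differ
by more than $2\eta$. By Lemma~\ref{direction}(i), either
$(y|y_1)_w<r$ or $(z|z_1)_w<r$. Suppose it is the former. Then
$d(y,y_1)\geq2\rho-2r\geq1$, and so
$\varrho_w(y,y_1)\geq e^{-\kappa r}/4=1/M$. The other case is the same.

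For (ii), note that $(y|y')_w\geq d(w,y)-1\geq r$, and similarly for
$z,z'$. By Lemma~\ref{direction}(i) the angles $t_w(y,z)$ and
$t_w(y',z')$ differ by at most $2\eta$. If one of them has a
representative in $(-\frac15,\frac15)$, the conclusion follows from (i)
for all $c$. Otherwise both have representatives in
$[\frac15,\frac45]$, and the conclusion holds unless $c$ lies between
$f_w(y,z)$ and $f_w(y',z')$. These two numbers differ by at most
$M(D_w(y,y')+D_w(z,z'))$, which is at most the stated bound.
\end{proof}

We now lift paths. Fix $c$, and let $\gamma:[0,1]\to Z$ be a short path
of constant speed from $y\in O$ to $z\in O$. A \emph{system of jumps}
for $\gamma$ is a set $W$ of apexes, together with intervals
$[a_w,b_w]\subset[0,1]$ for $w\in W$, such that:
\begin{itemize}
\item for $w\in W$, the points $\gamma(a_w)$ and $\gamma(b_w)$ are at
distance at most $4r$ from $w$, and $d(\gamma(t),w)\geq2r$ for
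$t\notin(a_w,b_w)$;
\item for each apex $w\notin W$, we have $d(\gamma,w)\geq2r$.
\end{itemize}
The restriction of $\gamma$ to $[a_w,b_w]$ has length at most
$8r+\delta$, so it stays in $B(w,9r)$. Hence the intervals are
disjoint. The set $W$ is finite, since $\gamma$ has finite length and
the apexes are separated.

For $2r\leq R\leq4r$ there is a \emph{system of radius $R$}. It
consists of the apexes $w$ with $d(w,\gamma)\leq R$, with $a_w$ and
$b_w$ the first and last times at which $d(\gamma(t),w)\leq R$.

Suppose that a system of jumps is given, and let $w\in W$. The short
paths $\gamma|_{[0,a_w]}$ and $\gamma|_{[b_w,1]}$ stay at least $2r$
from $w$. By Lemma~\ref{thin}(i), both $(y|\gamma(a_w))_w$ and
$(z|\gamma(b_w))_w$ are at least $r$. Lemma~\ref{direction}(ii) now
gives
\[
 |\alpha_w(\gamma(a_w),\gamma(b_w))-t_w(y,z)|\leq2\eta .
\]
Consequently, if $x$ is a lift of $\gamma(a_w)$ and lies in
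$B(v,\rho)$, there is a lift $x^+\in B(v,\rho)$ of $\gamma(b_w)$ with
\begin{equation}\label{jump}
 |\theta_v(x^+)-\theta_v(x)-\omega_w^c(y,z)|\leq2\eta .
\end{equation}
It is the only lift in $B(v,\rho)$ for which the left side of
\eqref{jump} is less than $1/2$.

Starting from a point of $q^{-1}(y)$, lift $\gamma$ continuously
between the intervals, and cross each interval by passing from $x$ to
$x^+$. This defines a map $T_c^\gamma:q^{-1}(y)\to q^{-1}(z)$.

\begin{lemma}\label{systems}
The map $T_c^\gamma$ does not depend on the system of jumps.
\end{lemma}

\begin{proof}
We compare a given system $W$ with the system of radius $4r$. Let
$[a,b]$ be the interval of the latter at an apex $w$. Follow the lift
defined by $W$ from time $a$ to time $b$. It stays in one ball
$B(v,\rho)$. It suffices to show that the change in $\theta_v$ differs
from $\omega_w^c(y,z)$ by less than $1/2$.

If $w\in W$, then $[a_w,b_w]\subset[a,b]$. On each of $[a,a_w]$ and
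$[b_w,b]$ the change is at most $\eta$, by (Q3)(c). By \eqref{jump} the
total change is within $4\eta$ of $\omega_w^c(y,z)$.

If $w\notin W$, the lift is continuous on $[a,b]$ and the change is at
most $\eta$. Moreover $d(w,\gamma)\geq2r$, so $(y|z)_w\geq r$ by
Lemma~\ref{thin}(i). Lemmas~\ref{direction}(i) and \ref{winding}(i)
give $|\omega_w^c(y,z)|\leq\eta$.
\end{proof}

\begin{lemma}\label{comparison}
Let $\gamma$ and $\gamma'$ be short paths of constant speed from $y$ to
$z$ and from $y'$ to $z'$, where all four points are in $O$. Suppose
that $d(y,y')\leq s$ and $d(z,z')\leq s$, where $0\leq s\leq1$. Let
$x\in q^{-1}(y)$ and $x'\in q^{-1}(y')$ satisfy $d(x,x')\leq1$. Then
\begin{equation}\label{close}
 d\bigl(T_c^\gamma(x),T_c^{\gamma'}(x')\bigr)\leq7\delta
\end{equation}
for all $c$ outside a set of measure at most $Cs^\kappa$, where
$C=2M/(1-e^{-\kappa})$. If $s=0$, then \eqref{close} holds for all $c$.
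\end{lemma}

\begin{proof}
By Lemma~\ref{thin}(iii), $d(\gamma(t),\gamma'(t))\leq7\delta$ for all
$t$. Let $W$ be the system of radius $3r$ for $\gamma$. The same apexes
and intervals form a system of jumps for $\gamma'$, and by
Lemma~\ref{systems} we may use it for both paths. Call $c$ \emph{good}
if
\[
 |\omega_w^c(y,z)-\omega_w^c(y',z')|\leq2\eta
 \qquad\text{for all $w\in W$.}
\]
If $s=0$, every $c$ is good.

The points $\gamma(a_w)$, for $w\in W$, are at least $14r$ apart. Hence
the $j$-th apex of $W$, counted from either end of $\gamma$, is at
distance at least $\max\{\rho,\,14r(j-1)-3r-\delta\}\geq j$ from that
end. By Lemma~\ref{winding}(ii), the set of $c$ that are not good has
measure at most
\[
 2Ms^\kappa\sum_{j\geq1}e^{-\kappa(j-1)}=Cs^\kappa .
\]

Let $c$ be good. We show that the two lifts are at most $7\delta$ apart
at all times at which they are defined. This is so at time $0$. Between
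jumps their distance is a continuous function of time. By (Q2),
whenever it is less than $r/10$ it equals $d(\gamma(t),\gamma'(t))$,
and so is at most $7\delta$. Thus the bound persists up to the next
jump.

Consider a jump at $w$, and let $u,u'$ be the positions of the two
lifts at time $a_w$. They are at most $7\delta$ apart, so they lie in
the same ball $B(v,\rho)$. By (Q3)(c),
$|\theta_v(u)-\theta_v(u')|\leq\eta$. By (Q2) there is a lift $u''$ of
$\gamma'(b_w)$ within $7\delta$ of $u^+$. It too lies in $B(v,\rho)$,
and $|\theta_v(u'')-\theta_v(u^+)|\leq\eta$. Using \eqref{jump} and the
fact that $c$ is good, we get
\[
 |\theta_v(u'')-\theta_v(u')-\omega_w^c(y',z')|\leq6\eta<1/2 .
\]
Therefore $u''$ is the point to which the second lift jumps, and the
bound persists.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{section}]
By (Q2), two lifts of a point of $O$ that are less than $r/10$ apart
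coincide. The case $s=0$ of Lemma~\ref{comparison} therefore shows that
$T_c^\gamma$ depends only on $c$ and the endpoints of $\gamma$. Denote
it by $T_c(y,z)$. The construction is equivariant: for $g\in G$ and
$u\in q^{-1}(y)$,
\begin{equation}\label{equivariant}
 T_c(\bar gy,\bar gz)(gu)=g\,T_c(y,z)(u).
\end{equation}
Let $x\in\bar G$. Since $o$ has trivial stabilizer, the map
$g\mapsto go$ is a bijection from the set of lifts of $x$ onto
$q^{-1}(x\bar o)$. We may thus define a section by
\[
 \sigma_c(x)\,o=T_c(\bar o,x\bar o)(o).
\]

For fixed $x$, this depends on $c$ only through comparisons with
finitely many numbers $f_w(\bar o,x\bar o)$. This proves (i).

If $d(o,go)\leq1$, a short path from $\bar o$ to $\bar g\bar o$ has
length at most $1+\delta$ and needs no jumps. Its lift from $o$ ends
within $2+\delta$ of $go$, and hence at $go$. This proves (ii).

For (iii), apply Lemma~\ref{comparison} to the pairs
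$(\bar o,x\bar o)$ and $(\bar a^{-1}\bar o,x\bar b\bar o)$, with
initial points $o$ and $a^{-1}o$. For $c$ outside a set of measure at
most $Cs^\kappa$, the point
$T_c(\bar a^{-1}\bar o,x\bar b\bar o)(a^{-1}o)$ is within $7\delta$ of
$\sigma_c(x)o$. The point $\sigma_c(x)bo$ is also a lift of
$x\bar b\bar o$, and it is within $1$ of $\sigma_c(x)o$. So these two
lifts coincide. Applying $a$ and using \eqref{equivariant}, we obtain
\[
 T_c(\bar o,\bar ax\bar b\bar o)(o)=a\sigma_c(x)bo .
\]
That is, $\sigma_c(\bar ax\bar b)=a\sigma_c(x)b$.
\end{proof}

The estimate in Proposition~\ref{section} is uniform, and this allows
us to pass through infinitely many quotients.

\begin{theorem}\label{limit}
Let $G_0$ be finitely generated, and let $\Gamma$ be the direct limit
of a sequence of rotation quotients $G_0\to G_1\to G_2\to\cdots$, all
with the same constants $\delta$ and $\rho$. Let $E_k$ and $o_k$ be the
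space and base point belonging to $G_k\to G_{k+1}$. Suppose that there
are $L>0$ and $0<\lambda<1$ such that
\begin{equation}\label{contraction}
 d_{E_k}(o_k,so_k)\leq L\lambda^k
 \qquad\text{for all $s\in S$ and $k\geq0$.}
\end{equation}
If every $G_k$ is exact \textup{(}respectively, bi-exact\textup{)},
then so is $\Gamma$.
\end{theorem}

\begin{proof}
Choose $c_0,c_1,\dots$ independently and uniformly in $(0,1)$. Let
$\tau_l:G_{l+1}\to G_l$ be the section given by
Proposition~\ref{section} with parameter $c_l$. For $g\in G_0$ write
$g_l$ for its image in $G_l$. By \eqref{contraction} and
Proposition~\ref{section}(ii), we have $\tau_l(g_{l+1})=g_l$ as soon as
$|g|L\lambda^l\leq1$.

Fix $k$ with $L\lambda^k\leq1$. Given $x\in\Gamma$, choose a lift
$g\in G_0$ and put
\[
 \sigma(x)=\tau_k\tau_{k+1}\cdots\tau_{N-1}(g_N)\in G_k,
 \qquad\text{$N$ large.}
\]
By the previous paragraph this is eventually independent of $N$. It is
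also independent of $g$, because two lifts of $x$ have the same image
in $G_N$ for large $N$. Thus $\sigma$ is a section of $G_k\to\Gamma$.
It is measurable by Proposition~\ref{section}(i).

Let $s,t\in S$. Use the lift $sgt$ to compute $\sigma(sxt)$, and take
$N$ large enough for both $g$ and $sgt$. For $k\leq l\leq N$ put
$x_l=\tau_l\cdots\tau_{N-1}(g_N)$, so that $x_N=g_N$ and
$x_k=\sigma(x)$. If
\begin{equation}\label{level}
 \tau_l(sx_{l+1}t)=s\,\tau_l(x_{l+1})\,t
\end{equation}
for all $k\leq l<N$, then $\sigma(sxt)=s\sigma(x)t$. The element
$x_{l+1}$ is independent of $c_l$. So, by
Proposition~\ref{section}(iii), equation \eqref{level} fails with
probability at most $C(L\lambda^l)^\kappa$. It follows that $\sigma$ is
an $\eps_k$-section, where
\[
 \eps_k=\frac{CL^\kappa\lambda^{\kappa k}}{1-\lambda^\kappa}.
\]
Since $\eps_k\to0$, Theorem~\ref{gluing} applies.
\end{proof}

\section{Burnside groups}

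It remains to check that the approximation of Burnside groups in
\cite{DeG,Co} consists of rotation quotients. We recall the
construction, following \cite{Co}.

The \emph{cone} of radius $\rho$ over a metric space $Y$ is
$Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to a point, the apex.
The distance $d$ between $(y,s)$ and $(y',s')$ is given by
\begin{equation}\label{cone}
 \cosh d=\cosh s\cosh s'-\sinh s\sinh s'\cos\phi,\qquad
 \phi=\min\Bigl\{\pi,\frac{d_Y(y,y')}{\sinh\rho}\Bigr\}.
\end{equation}
Let $X$ be a length space with a family of strongly quasi-convex
subsets $Y$, each carrying its induced length metric. The
\emph{cone-off} $\dot X$ is obtained by attaching the cone over each
$Y$ along $Y\times\{\rho\}$. We use the following basic properties of
its metric \cite{Co}. It is a length metric, and the inclusion
$X\to\dot X$ is $1$-Lipschitz. The apexes are at least $2\rho$ from
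each other and at least $\rho$ from $X$. The open $\rho$-ball about an
apex $v$ is the corresponding cone with its base removed. On this ball
$d(v,(y,s))=s$, and the metric agrees locally with \eqref{cone}.

\begin{proposition}[Delzant--Gromov, Coulon]\label{approximation}
There are constants $\delta\geq1$ and $\rho\geq10^5\delta$ with the
following property. Let $G_0$ be a non-cyclic torsion-free hyperbolic
group and let $n$ be a sufficiently large odd integer. Then $G_0/G_0^n$
is infinite, and it is the direct limit of a sequence of epimorphisms
$G_0\to G_1\to\cdots$ of hyperbolic groups. Each $G_k$ acts properly
and cocompactly by isometries on a length space $X_k$. There is a
number $0<\lambda<1$, independent of $k$, such that the following hold,
where $X$ denotes $X_k$ with its metric multiplied by $\lambda$.
\begin{enumerate}
\item There is a $G_k$-invariant family of strongly quasi-convex
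subsets $Y\subset X$. The stabilizer of each $Y$ is an infinite cyclic
group $\langle g_Y\rangle$, and the stable translation length of
$g_Y^n$ on $X$ is at least $\sinh\rho$.
\item Let $K$ be the subgroup generated by the elements $g_Y^n$, and
let $\dot X$ be the cone-off of radius $\rho$ over the family. Then
$G_{k+1}=G_k/K$ and $X_{k+1}=\dot X/K$. The latter is a
$\delta$-hyperbolic length space.
\item For each $Y$ we have
$K\cap\langle g_Y\rangle=\langle g_Y^n\rangle$.
\item If $x\in\dot X$ is at least $\rho/20$ from every apex, then the
quotient map $\dot X\to X_{k+1}$ carries $B(x,\rho/100)$ isometrically
onto the ball of the same radius about the image of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
This is the sequence constructed in the proof that $G_0/G_0^n$ is
infinite in \cite{Co}, which follows \cite{DeG}. The sets $Y$ are the
cylinders of the primitive hyperbolic elements of small translation
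length. The induction there maintains the hypothesis that every
elementary subgroup of $G_k$ is cyclic, and it uses the same constants
and the same rescaling factor at every step. Item (i) is part of the
verification of the small cancellation hypotheses in the induction
step. Items (ii)--(iv) are conclusions of the small cancellation
theorem and of the results on rotation families on which it rests. We
have weakened the numerical constants. In \cite{Co} the radius $\rho$
may be taken as large as desired once $\delta$ is fixed.
\end{proof}

Choose $o_0\in X_0$, and let $o_{k+1}$ be the image of $o_k$ under
$X_k\to\dot X\to X_{k+1}$.

\begin{proposition}\label{verification}
Each map $G_k\to G_{k+1}$ is a rotation quotient, with $E_k=\dot X$,
with $V$ the set of apexes and with base point $o_k$. Moreover
\eqref{contraction} holds.
\end{proposition}

\begin{proof}
The stabilizer of $o_0$ is finite, hence trivial. As observed after
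Proposition~\ref{section}, if $o_k$ has trivial stabilizer in $G_k$,
then $o_{k+1}$ has trivial stabilizer in $G_{k+1}$. Since $o_k\in X$,
it is at least $\rho$ from the apexes of $\dot X$. Conditions (Q1) and
(Q2) are items (ii) and (iv) of Proposition~\ref{approximation}. The
equivariant maps $X_k\to\dot X$ and $X_k\to X_{k+1}$ are
$\lambda$-Lipschitz. This gives \eqref{contraction}, with
$L=\max_{s\in S}d_{X_0}(o_0,so_0)$.

It remains to construct the functions $\theta_v$. Choose an apex $v$ in
each $G_k$-orbit. Let $Y$ be the base of its cone, put $g=g_Y$, and fix
$y_0\in Y$. By item (i),
\[
 d_X(y_0,g^jy_0)\geq\frac{|j|}{n}\sinh\rho\qquad\text{for all $j\in\Z$.}
\]
Hence the formula
\[
 \theta(y)=\inf_{j\in\Z}
 \Bigl(\frac jn+\frac{d_X(y,g^jy_0)}{\sinh\rho}\Bigr)
\]
defines a real-valued function on $Y$. It satisfies
\[
 \theta(gy)=\theta(y)+\frac1n,\qquad
 |\theta(y)-\theta(y')|\leq\frac{d_Y(y,y')}{\sinh\rho}.
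\]
Put $\theta_v(y,s)=\theta(y)$ for $0<s<\rho$. For every other apex $v'$
in the orbit of $v$, choose $u\in G_k$ with $uv=v'$ and put
$\theta_{v'}=\theta_v\circ u^{-1}$. The stabilizer of $v$ is
$\langle g\rangle$, and it changes $\theta_v$ only by constants. This
gives (Q3)(a). Item (iii) gives (Q3)(b), with $h=g^n$.

Finally, \eqref{cone} can be rewritten as
\[
 \sinh^2\frac d2=\sinh^2\frac{s-s'}2+\sinh s\,\sinh s'\,\sin^2\frac\phi2 .
\]
If $s,s'>r/2$, it follows that
$\sin(\phi/2)\leq\sinh(d/2)/\sinh(r/2)$. When $\phi<\pi$, the values of
$\theta_v$ at the two points differ by at most $\phi$. Subdividing a
path finely, we conclude that along a path of length $\ell$ in the
shell, $\theta_v$ varies by at most $\ell/\sinh(r/2)$. Since
$\rho/\sinh(\rho/20)<\eta$, condition (Q3)(c) holds.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a non-cyclic torsion-free hyperbolic group. There is an
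integer $n_0$ such that $G/G^n$ is bi-exact, and in particular exact,
for every odd $n\geq n_0$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{approximation} with $G_0=G$. The groups $G_k$
are hyperbolic, hence bi-exact. By Proposition~\ref{verification} the
hypotheses of Theorem~\ref{limit} are satisfied.
\end{proof}

\begin{corollary}\label{burnside}
There is an integer $n_0$ such that the following hold for all odd
$n\geq n_0$ and all integers $m\geq2$.
\begin{enumerate}
\item The group $B(m,n)$ is bi-exact. In particular it has Property
$A$, and its reduced $C^*$-algebra is exact.
\item It embeds uniformly in a Hilbert space and satisfies the Coarse
Baum--Connes Conjecture. Its Baum--Connes assembly map with
coefficients is split injective.
\item Its von Neumann algebra is a solid $\mathrm{II}_1$ factor. This
factor is prime and does not have property Gamma.
\end{enumerate}
\end{corollary}

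\begin{proof}
Theorem~\ref{main} gives (i) for $m=2$. For odd $n\geq665$ every
$B(m,n)$ embeds in $B(2,n)$ \cite{Sh}, so (i) holds for all $m$ with
one value of $n_0$. Item (ii) follows from (i) by \cite{Yu} and
\cite{Hi}.

The group $B(m,n)$ is non-amenable \cite{Ad2}, and its non-trivial
elements have finite cyclic centralizers \cite{Ad1}. Its von Neumann
algebra is therefore a non-amenable $\mathrm{II}_1$ factor. The von
Neumann algebra of a bi-exact group is solid, meaning that every
diffuse subalgebra has amenable relative commutant. A non-amenable
solid factor is prime and does not have property Gamma
\cite{Oz2}, \cite[Chapter~15]{BO}.
\end{proof}

\begin{corollary}
There exist infinite bi-exact groups of finite exponent with Kazhdan's
property \textup{(}T\textup{)}.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to a torsion-free cocompact lattice $G$ in
$\mathrm{Sp}(2,1)$. The quotient $G/G^n$ is infinite by
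Proposition~\ref{approximation}, and it inherits property (T).
\end{proof}

\begin{remark}
The argument depends on the rotation groups being cyclic, which is what
provides the real-valued angles $\theta_v$. In the constructions of
non-exact groups by small cancellation, the rotation groups are
fundamental groups of expanding graphs, and condition (Q3) fails. We
have not treated even exponents, where dihedral stabilizers occur. Nor
have we decided whether $B(m,n)$ has finite asymptotic dimension.
\end{remark}

\end{document}
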